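\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\Zp}{\Z^\wedge_p}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Spaces with a Sylow transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}
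\begin{document}

\begin{abstract}
Which spaces are classifying spaces of $p$-local finite groups? Haynes Miller conjectured that they are the $p$-complete spaces which receive, from the classifying space of a finite $p$-group, a monomorphism with a stable transfer. We prove this conjecture. We also show that the same condition, for a discrete $p$-toral group, characterizes the classifying spaces of $p$-local compact groups. In the finite case a splitting of $p$-adic cochains is enough. As an application we construct the Chevalley $p$-local finite groups at every prime, without the classification of $p$-compact groups.
\end{abstract}
\maketitle

\section*{Introduction}

Andersen, Castellana, Franjou, Jeanneret, and Scherer showed in \cite{ACFJS} that $p$-compact groups and $p$-local finite groups have Noetherian $p$-adic cohomology. These two families are defined in very different ways. A $p$-compact group is a space satisfying a finiteness condition \cite{DW}. A $p$-local finite group \cite{BLO1} is an algebraic structure $(S,\cF,\cL)$, from which a space $|\cL|^\wedge_p$ is built afterwards. The same is true of the $p$-local compact groups \cite{BLO2}, which include both families. Yet in both cases the key estimate of \cite{ACFJS} comes from a transfer to a Sylow subgroup. We prove that the existence of such a transfer can serve as the definition.

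Write $\Sp[K]$ for the $p$-completion of $\Sigma^\infty_+K$. Let $S$ be a discrete $p$-toral group, that is, a group with a normal subgroup $(\Z/p^\infty)^r$ of finite $p$-power index. Let $Y$ be a connected $p$-complete space. A map $f\colon BS\to Y$ is a \emph{monomorphism} if it is essential on every subgroup of order $p$. A \emph{transfer} for $f$ is a map $t\colon \Sp[Y]\to\Sp[BS]$ such that
\begin{equation}\label{frob}
f\circ t\simeq 1\qquad\text{and}\qquad (f,1)\circ t\simeq(1\wedge t)\circ\Delta\colon \Sp[Y]\to\Sp[Y\times BS].
\end{equation}
The second relation is Frobenius reciprocity. No coherence is required of the homotopies. We call $f$ a \emph{Sylow inclusion} if there are a $p$-local compact group $(S,\cF,\cL)$ and an equivalence $|\cL|^\wedge_p\simeq Y$ under $BS$. When $S$ is finite, $(S,\cF,\cL)$ is a $p$-local finite group.

\medskip
\noindent{\bf Theorem~\ref{thm:main}.}
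\emph{Let $S$ be a discrete $p$-toral group and $Y$ a connected $p$-complete space. A map $f\colon BS\to Y$ is a Sylow inclusion if and only if it is a monomorphism and has a transfer.}
\medskip

For finite $S$ this is a conjecture of Haynes Miller, recorded in \cite{Ra2,RS}. Ragnarsson constructed the transfer of a $p$-local finite group \cite{Ra1}, and he proved the conjecture for elementary abelian $S$ \cite{Ra2}. Ragnarsson and Stancu \cite{RS} showed that $t\circ f$ is the characteristic idempotent of a saturated fusion system. This identifies the stable homotopy type of $Y$. They reduced the unstable statement to two assumptions on maps $BP\to Y$, which as far as we know have remained open. For infinite $S$, a transfer on the cochains of a $p$-local compact group was obtained in \cite{BCHV}.

In the finite case we can replace stable homotopy by homological algebra. Duality and order are defined in Section~\ref{sec:cochains}. Duality is the Gorenstein condition of \cite{DGI}, which is known for $p$-local finite groups \cite{CCM}.

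\medskip
\noindent{\bf Theorem~\ref{thm:cochains}.}
\emph{Let $Y$ be a connected $p$-complete space with finite fundamental group and mod $p$ cohomology of finite type. Let $S$ be a finite $p$-group and $f\colon BS\to Y$ a monomorphism. The following are equivalent:
\begin{enumerate}
\item $f$ is a Sylow inclusion;
\item $C^*(Y;\Zp)\to C^*(BS;\Zp)$ has a retraction in the derived category of $C^*(Y;\Zp)$-modules;
\item $Y$ satisfies duality and has order $|S|$.
\end{enumerate}}
\medskip

Transfers can be constructed with no knowledge of fusion, so Theorem~\ref{thm:main} produces fusion systems. Write $K^{h\psi}$ for the homotopy equalizer of a self-map $\psi$ of $K$ and the identity.

\medskip
\noindent{\bf Theorem~\ref{thm:chevalley}.}
\emph{Let $X$ be a connected $p$-compact group. Let $\psi$ be a self-equivalence of $BX$ such that $1$ is not an eigenvalue of $\psi^*$ on the indecomposables of $H^*(BX;\Zp)\otimes\Q$. Then $BX^{h\psi}$ is the classifying space of a $p$-local finite group.}
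\medskip

For odd $p$ and twisted unstable Adams operations, this is the main theorem of Broto and M{\o}ller \cite{BM}, whose proof goes through the classification of $p$-compact groups. For the $2$-compact group $DI(4)$ it concerns Benson's spaces \cite{Be}, whose fusion systems were constructed by Levi and Oliver \cite{LO}. Our proof treats all $X$ and all $p$ at once.

The main point of the paper is that $\Sp[\Map(BP,Y)]$ is a functor of the \emph{spectrum} $\Sp[Y]$, for every finite $p$-group $P$. We deduce this from the Segal conjecture for smash powers, proved by Bergsaker and Rognes \cite{BR}. A transfer for $f$ then induces transfers on all mapping spaces, and these yield both saturation and the linking system.

\section{The mapping space as a stable invariant}
\label{sec:segal}

Homology and cohomology have coefficients in $\F_p$ unless others are shown. We work in $\infty$-categories, so limits and colimits of spaces and spectra are homotopy limits and colimits.

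A space is \emph{$p$-finite} if it has finitely many components, each with finitely many nonzero homotopy groups, all of them finite $p$-groups. We regard a tower $K=(K_i)$ of $p$-finite spaces as a $p$-profinite space, and set
\[
H^*(K)=\colim H^*(K_i),\qquad \pi_0K=\lim\pi_0K_i,\qquad \Sp[K]=\lim\Sp[K_i].
\]
Mapping spaces and homotopy fixed points are formed levelwise. We use two standard facts \cite{Mo,Lu}. A map of $p$-profinite spaces is an equivalence if and only if it is an isomorphism on cohomology, and if and only if it is an equivalence on limits. A $p$-complete space with cohomology of finite type is the limit of a canonical tower with the same cohomology, and we identify it with that tower. The spectrum $\Sp[K]$ is connective and $p$-complete, and by Lemma~\ref{lem:limits} its homology is the dual of $H^*(K)$. So the two meanings of $\Sp[K]$ agree.

Let $P$ be a finite $p$-group. A genuine $P$-spectrum $E$ is \emph{Borel complete} if $E^Q\simeq E^{hQ}$ for all $Q\le P$. For a spectrum $E$ with $P$-action, let $E^{\tau P}$ denote the geometric fixed points of the Borel complete spectrum $F(EP_+,E)$. This is the proper Tate construction, a lax monoidal functor of $E$. It is the cofibre of the map to $E^{hP}$ assembled from the transfers of the connected coverings of $BP$ of degree greater than one. It therefore depends only on the space $BP$ and the local system $E$. In particular, when the action is trivial, the space $\aut(BP)$ of self-equivalences acts on $E^{\tau P}$, naturally in $E$. For a tower $K$ with $P$-action there is a natural map
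\[
\eta\colon\Sp[K^{hP}]\to\Sp[K]^{hP}\to\Sp[K]^{\tau P}.
\]
It is compatible with products, and with $\aut(BP)$ when the action is trivial.

We shall use the following extension of Carlsson's theorem \cite{Ca}.

\begin{theorem}[Bergsaker--Rognes \cite{BR}]\label{thm:BR}
Let $B$ be a bounded below spectrum with homology of finite type. Then $(B^{\wedge P})^P\to(B^{\wedge P})^{hP}$ is an equivalence after $p$-completion.
\end{theorem}

\begin{lemma}\label{lem:borel}
Let $K$ be a $p$-finite space with $P$-action, and let $K^\sharp=\Map(EP,K)$. The genuine $P$-spectrum $(\Sigma^\infty_+K^\sharp)^\wedge_p$ is Borel complete.
\end{lemma}

\begin{proof}
We have $K^\sharp=\Tot K^\bullet$ with $K^n=\Map(P^{n+1},K)$. Let $Q\le P$. Since $Q$ acts freely on $P^{n+1}$, the $Q$-space $K^n$ is of the form $\Map(Q,K')$, where $K'$ is a finite power of $K$ with no action. Thus $\Sigma^\infty_+K^n=(\Sigma^\infty_+K')^{\wedge Q}$, and $(\Sigma^\infty_+K^n)^\wedge_p$ is Borel complete by Theorem~\ref{thm:BR}. Limits of Borel complete spectra are Borel complete. So it suffices to show that
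\[
(\Sigma^\infty_+K^\sharp)^\wedge_p\to\Tot(\Sigma^\infty_+K^\bullet)^\wedge_p
\]
is an equivalence on $Q$-fixed points for each $Q$.

By the tom Dieck splitting, this map of fixed points is a finite sum of maps
\[
\Sp[(K^{hH})_{hW}]\to\Tot\Sp[((K^\bullet)^H)_{hW}],
\]
where $H\le Q$ and $W=N_Q(H)/H$. The spaces $((K^n)^H)_{hW}$ are $p$-finite, and their homotopy vanishes above a degree independent of $n$. Their totalization is $(K^{hH})_{hW}$, as one sees by taking fibres over $BW$. Proposition~\ref{prop:tot} now applies.
\end{proof}

\begin{theorem}\label{thm:segal}
Let $K$ be a tower of $p$-finite spaces with $P$-action.
\begin{enumerate}
\item The map $\eta\colon\Sp[K^{hP}]\to\Sp[K]^{\tau P}$ is an equivalence.
\item Suppose that the action is trivial and that $[BQ,K]$ is finite for all $Q\le P$. Then $[\Sp[BP],\Sp[K]]$ is a free $\Zp$-module. A basis is given by the maps $g\circ\tr_Q^P$, where $(Q,g)$ runs over the $P$-conjugacy classes of pairs with $Q\le P$ and $g\in[BQ,K]$.
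\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:borel}, $\lim_i(\Sigma^\infty_+K_i^\sharp)^\wedge_p$ is the Borel complete spectrum associated with $\Sp[K]$. By Lemma~\ref{lem:limits}, geometric fixed points commute with this limit and with the $p$-completion. The geometric fixed points of $\Sigma^\infty_+K_i^\sharp$ are $\Sigma^\infty_+K_i^{hP}$, which gives (1). For (2), take $\pi_0$ of the tom Dieck splittings and pass to the limit. There is no $\lim^1$ term, since the homotopy groups involved are finitely generated $\Zp$-modules.
\end{proof}

When $K$ is the classifying space of a finite $p$-group, part (2) is the form of the Segal conjecture given by Lewis, May, and McClure \cite{LMM}. For elementary abelian $P$, the link between mapping spaces and the Segal conjecture goes back to Lannes and Zarati \cite{LZ,La}.

\section{Fusion in a space with a transfer}
\label{sec:fusion}

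In this section $f\colon BS\to Y$ is a monomorphism with a transfer $t$. As $H^*(Y)$ is a summand of $H^*(BS)$, it is of finite type.

We recall some facts from \cite[\S\S1, 6]{BLO2}. A discrete $p$-toral group $P$ is locally finite and satisfies the descending chain condition on subgroups. Its maximal divisible subgroup is denoted by $P^\circ$. For $P\le S$, the group $\Out_S(P)=N_S(P)/PC_S(P)$ is a finite $p$-group. The set $\Rep(P,S)$ of $S$-conjugacy classes of homomorphisms is finite when $P$ is finite. We have $[BP,BS^\wedge_p]=\Rep(P,S)$, and the component of $\varphi$ in $\Map(BP,BS^\wedge_p)$ is $BC_S(\varphi P)^\wedge_p$.

If $P$ is an increasing union of finite subgroups $P_m$, and $K$ is a tower of $p$-finite spaces, then
\begin{equation}\label{cont}
[BP,K]=\lim_m\,[BP_m,K].
\end{equation}
Indeed the spaces $\Map(BP_m,K_i)$ have finite homotopy groups, so no $\lim^1$ term occurs.

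For a map $g\colon BP\to Y$, define its set of \emph{lifts} by
\[
\Lambda(g)=\{\varphi\in\Rep(P,S)\mid f\circ B\varphi\simeq g\}.
\]
We write $g|_Q$ for the restriction of $g$ to $BQ$. Following \cite{BLO1}, let $\cF$ be the category of subgroups of $S$ whose morphisms are the homomorphisms $\varphi\colon P\to Q$ with $f\circ B\varphi\simeq f|_P$. These are injective because $f$ is a monomorphism, and $\cF$ is a fusion system. We prove that it is saturated by attaching weights to the lifts. The resulting counts are modelled on the usual ones for characteristic bisets, as in \cite{RS}.

\subsection{The case of finite groups}

Let $P$ be a finite $p$-group. Write $C_g$ for the component of $g$ in $\Map(BP,Y)$, and $C_\varphi$ for the component of $\varphi$ in $\Map(BP,BS^\wedge_p)$. Both are regarded as towers.

\begin{lemma}\label{lem:weights}
The cohomology of $\Map(BP,Y)$ is of finite type. For $\varphi\in\Lambda(g)$ there are an element $w(\varphi)\in\F_p$ and a map $t_\varphi\colon\Sp[C_g]\to\Sp[C_\varphi]$ with the following properties.
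\begin{enumerate}
\item We have $\sum_{\varphi\in\Lambda(g)}w(\varphi)=1$, and $w(\varphi\alpha)=w(\varphi)$ for every isomorphism $\alpha\colon P'\to P$.
\item The self-map $f\circ t_\varphi$ of $\Sp[C_g]$ induces multiplication by $w(\varphi)$ on homology.
\item The map $t_\varphi$ is equivariant for any topological group which acts on $BP$ and fixes the class $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Y_P=\Map(BP,Y)$ and $B_P=\Map(BP,BS^\wedge_p)$, and let $f_P\colon B_P\to Y_P$ be induced by $f$. Give all spectra the trivial action. By Theorem~\ref{thm:segal}, $t^{\tau P}$ is an $\aut(BP)$-equivariant map $t_P\colon\Sp[Y_P]\to\Sp[B_P]$ with $f_P\circ t_P\simeq1$. In particular $H^*(Y_P)$ is of finite type.

For $K=Y$ or $BS^\wedge_p$, the pairing $\Sp[Y]^{\tau P}\wedge\Sp[K]^{\tau P}\to\Sp[Y\times K]^{\tau P}$ corresponds under $\eta$ to the cross product. By the K\"unneth theorem it is an equivalence after $p$-completion. Hence $(1\wedge t)^{\tau P}\simeq 1\wedge t_P$, and $t_P$ satisfies Frobenius reciprocity. It follows that $t_P^*\colon H^*(B_P)\to H^*(Y_P)$ is $H^*(Y_P)$-linear, with $t_P^*(1)=1$.

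Let $1_\varphi$ and $1_g$ be the idempotents in $H^0$ given by the components. By linearity, $t_P^*(1_\varphi)=w(\varphi)1_g$ for a scalar $w(\varphi)$. Let $t_\varphi$ be the restriction of $t_P$ to $\Sp[C_g]$, followed by the projection onto $\Sp[C_\varphi]$. Then (1) follows from $t_P^*(1)=1$ and naturality in $BP$. Part (2) follows from linearity, and (3) from the equivariance of $t_P$.
\end{proof}

\begin{lemma}\label{lem:extfinite}
Let $P$ be a normal subgroup of a finite $p$-group $R$, and let $g\colon BR\to Y$ be a map. If $\varphi\in\Lambda(g|_P)$ is fixed by $R$ and $w(\varphi)\ne0$, then $\varphi$ is the restriction of an element of $\Lambda(g)$.
\end{lemma}

\begin{proof}
The group $\Gamma=R/P$ acts on the model $ER/P$ of $BP$, and $\Map(BP,K)^{h\Gamma}=\Map(BR,K)$. The components $C_\varphi$ and $C=C_{g|_P}$ are invariant. By Lemma~\ref{lem:weights}, $f\circ t_\varphi$ is an equivariant self-equivalence of $\Sp[C]$. So $\Sp[C_\varphi]\to\Sp[C]$ has an equivariant section. Applying Theorem~\ref{thm:segal} to $\Gamma$, we find that $\Sp[C_\varphi^{h\Gamma}]\to\Sp[C^{h\Gamma}]$ has a section. The map $C_\varphi^{h\Gamma}\to C^{h\Gamma}$ is thus injective on $H^0$, and hence surjective on the profinite sets of components. A preimage of $g$ is the required lift.
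\end{proof}

\subsection{The case of discrete $p$-toral groups}

The next three lemmas are needed only when $S$ is infinite. The first uses the bound on torsion.

\begin{lemma}\label{lem:finite}
The ring $H^*(BS)$ is a finitely generated $H^*(Y)$-module. For every discrete $p$-toral group $P$ and every $g\colon BP\to Y$, the set $\Lambda(g)$ is finite.
\end{lemma}

\begin{proof}
The quotient of $H^*(BS)$ by the ideal generated by $f^*H^{>0}(Y)$ is a Noetherian unstable algebra. If it were infinite, it would have a map to $H^*(B\Z/p)$ which is nonzero in positive degrees \cite{Re}. Maps from $B\Z/p$ to a $p$-profinite space are classified by maps of unstable algebras \cite{La,Mo}. We would obtain a subgroup of order $p$ on which $f$ is null. This proves the first assertion. For $T=S^\circ$, the same argument shows that $H^*(BT)$ is finite over $H^*(Y)$.

The torsion of $H^*(BS;\Zp)$ is killed by $[S:T]$, and hence so is that of its summand $H^*(Y;\Zp)$. By \cite[Lemma~2.2]{ACFJS}, every class in $H^*(Y)$ then has a power which lifts to $H^*(Y;\Zp)$. By Nakayama's lemma, $H^*(BT;\Zp)$ is finite over $H^*(Y;\Zp)$. Since $H^*(BP^\circ;\Zp)$ is a domain, the ring map $(g|_{P^\circ})^*$ has only finitely many extensions to $H^*(BT;\Zp)$. A homomorphism $P^\circ\to S$ lands in $T$ and is determined by its effect on $H^2(BT;\Zp)$. So only finitely many homomorphisms $P^\circ\to S$ lift $g|_{P^\circ}$.

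Finally, write $P=AP^\circ$ with $A$ finite. A homomorphism on $P$ is determined by its restrictions to $A$ and $P^\circ$, and $\Rep(A,S)$ is finite.
\end{proof}

Let $P^\circ[m]$ be the subgroup of elements of $P^\circ$ of order dividing $p^m$. Choose a finite subgroup $A$ with $AP^\circ=P$, and put $P_m=A\cdot P^\circ[m]$. Given $g\colon BP\to Y$, put $\Lambda_m=\Lambda(g|_{P_m})$. By \eqref{cont}, the finite set $\Lambda(g)$ is the limit of the finite sets $\Lambda_m$. Call $n$ \emph{separating} if $\Lambda(g)\to\Lambda_n$ is injective. For $m\ge n$ and $\varphi\in\Lambda(g)$, let $\Lambda^n_m(\varphi)$ be the set of elements of $\Lambda_m$ with the same image as $\varphi$ in $\Lambda_n$. Fix once and for all a nonprincipal ultrafilter $\mathcal U$ on the positive integers. For $n$ separating, set
\[
w(\varphi)=\lim_{m\to\mathcal U}\ \sum_{\psi\in\Lambda^n_m(\varphi)}w(\psi)\in\F_p .
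\]
For finite $P$ this is the previous weight.

\begin{lemma}\label{lem:limitweights}
The element $w(\varphi)$ is independent of $n$ and of $A$, and Lemma~\ref{lem:weights}(1) holds for discrete $p$-toral groups.
\end{lemma}

\begin{proof}
Let $n'\ge n$ be separating. For large $m$, the sets $\Lambda_m$ and $\Lambda(g)$ have the same image in $\Lambda_{n'}$. Then $\Lambda^n_m(\varphi)=\Lambda^{n'}_m(\varphi)$, and these sets partition $\Lambda_m$. So $w(\varphi)$ is independent of $n$, and the weights add up to $1$.

Let $A'$ be another choice, with associated subgroups $P'_m$. For large $k$, the images of $P_k$ and $P'_k$ in $P/P^\circ[k]$ are complements to $P^\circ/P^\circ[k]$. They differ by a class in $H^1(P/P^\circ;P^\circ/P^\circ[k])$. The projection $P^\circ/P^\circ[k]\to P^\circ/P^\circ[l]$ is isomorphic to multiplication by $p^{l-k}$ on $P^\circ$, so it kills this class for some $l$. Hence a single element of $P^\circ$ conjugates $P_m$ to $P'_m$ for all $m\ge l$. Inner automorphisms of $P$ fix $g$ and the class $\varphi$. Taking $n\ge l$, we see from Lemma~\ref{lem:weights}(1) that $A$ and $A'$ give the same weight. Invariance under isomorphisms follows.
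\end{proof}

\begin{lemma}\label{lem:ext}
Lemma~\ref{lem:extfinite} holds for discrete $p$-toral groups $P\trianglelefteq R$.
\end{lemma}

\begin{proof}
Choose a finite subgroup $A\le R$ with $AR^\circ=R$ and $(A\cap P)P^\circ=P$. Use $A$ and $A\cap P$ to define $R_m$ and $P_m$. Let $k$ be separating for $g|_P$, and so large that $A\cap R^\circ\le R^\circ[k]$. Then $R_k\cap P^\circ=P^\circ[k]$, so $R_k\cap P=P_k$. It follows that $R_k$ normalizes $P_k$, and also $P_m=P_kP^\circ[m]$ for $m\ge k$.

Choose $m\ge k$ such that the weights of $\Lambda^k_m(\varphi)$ have nonzero sum. The finite $p$-group $R_kP_m$ acts on this set and preserves weights. Orbits with more than one element contribute zero to the sum, so some fixed element has nonzero weight. By Lemma~\ref{lem:extfinite} it extends to a lift of $g|_{R_kP_m}$. In particular, the finite set of elements of $\Lambda(g|_{R_k})$ which restrict to $\varphi|_{P_k}$ is nonempty. The limit of these sets over $k$ is nonempty, and by \eqref{cont} its elements are lifts of $g$ extending $\varphi$.
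\end{proof}

\begin{theorem}\label{thm:saturated}
The fusion system $\cF$ is saturated.
\end{theorem}

\begin{proof}
By \cite[Corollary~1.8]{BLO3} there are two things to check. First, a homomorphism on an increasing union of subgroups must lie in $\cF$ as soon as all its restrictions do. This follows from \eqref{cont}. Second, every $P\le S$ must be $\cF$-isomorphic to a subgroup $P'$ with two properties:
\begin{itemize}
\item $\Out_\cF(P')$ is finite, and has $\Out_S(P')$ as a Sylow $p$-subgroup;
\item every isomorphism $\chi\colon Q\to P'$ in $\cF$ extends in $\cF$ to the group $N_\chi$ of those $x\in N_S(Q)$ for which $\chi c_x\chi^{-1}\in\Aut_S(P')$.
\end{itemize}

The group $\Out_\cF(P)$ acts on the finite set $\Lambda(f|_P)$ and preserves weights. The stabilizer of $\varphi$ corresponds under $\varphi$ to the finite $p$-group $\Out_S(\varphi P)$. So $\Out_\cF(P)$ is finite. Since the weights add up to $1$, some $\varphi$ has nonzero weight and an orbit of length prime to $p$. Then $P'=\varphi P$ has the first property.

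Any isomorphism $\chi\colon Q\to P'$ in $\cF$ has $w(\chi)=w(\varphi)\neq0$, and its class in $\Rep(Q,S)$ is fixed by $N_\chi$. By Lemma~\ref{lem:ext}, this class extends to a lift of $f|_{N_\chi}$. After conjugation in $S$, the lift extends $\chi$ itself.
\end{proof}

\section{The space as a classifying space}
\label{sec:main}

We keep the notation of Section~\ref{sec:fusion}. A subgroup $P\le S$ is \emph{$\cF$-centric} if $C_S(\varphi P)=\varphi Z(P)$ for all $\varphi\in\Hom_\cF(P,S)$.

\begin{lemma}\label{lem:centric}
If $P$ is $\cF$-centric, then the natural map from $BZ(P)^\wedge_p$ to the component of $f|_P$ in $\Map(BP,Y)$ is an equivalence.
\end{lemma}

\begin{proof}
Put $Z=Z(P)$ and $Z_n=Z\cap P_n$. Choose $\varphi\in\Hom_\cF(P,S)$ with $w(\varphi)\ne0$. By the descending chain condition, there is a separating $n$ such that
\[
C_S(\varphi P_n)=\varphi Z\qquad\text{and}\qquad C_S(\varphi Z_n)=C_S(\varphi Z).
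\]
Since $Z$ is the product of a finite group and copies of $\Z/p^\infty$, we may also assume that $H_*(BZ_n)\to H_*(BZ)$ is onto.

For infinitely many $m$ there is a lift $\psi\colon P_m\to S$ of $g=f|_{P_m}$ with $w(\psi)\ne0$ and $\psi|_{P_n}=\varphi|_{P_n}$. The group $\psi P_m$ contains $\varphi P_n$ and centralizes $\varphi Z_n$. Therefore $C_S(\psi P_m)=\varphi Z$, and $C_\psi\simeq BZ^\wedge_p$.

The topological group $BZ_n$ acts on $BP_m$, because $Z_n$ is central. The induced action on $C_\psi$ is by translation. So $H_*(C_\psi)$ is generated, as a module over $H_*(BZ_n)$, by its class of degree zero. By Lemma~\ref{lem:weights}, the map $t_{\psi*}\colon H_*(C_g)\to H_*(C_\psi)$ is an injective map of such modules. It is nonzero in degree zero, and thus an isomorphism.

The natural map $BZ\to C_g$ is also $BZ_n$-equivariant. It is therefore onto in homology, and by comparing dimensions it is an isomorphism. Hence $BZ^\wedge_p\simeq C_g$. Now pass to the limit over these $m$.
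\end{proof}

Let $H^*(\cF)\subset H^*(BS)$ be the subring of \emph{stable elements}, those $a$ with $\varphi^*a=a|_Q$ for all $\varphi\in\Hom_\cF(Q,S)$.

\begin{lemma}\label{lem:stable}
For every finite $P\le S$, the map $t\circ f|_P$ is a $\Zp$-linear combination of maps $B\varphi\circ\tr_Q^P$ with $\varphi\in\Hom_\cF(Q,S)$. Moreover, $f^*$ is an isomorphism from $H^*(Y)$ onto $H^*(\cF)$.
\end{lemma}

\begin{proof}
Write $t\circ f|_P=\sum c_{Q,\varphi}\,B\varphi\circ\tr_Q^P$ in the basis of Theorem~\ref{thm:segal}(2). Frobenius reciprocity for $t$, and for the transfers of coverings, gives
\[
\sum c_{Q,\varphi}\,(f\circ B\varphi,B\varphi)\circ\tr_Q^P=\sum c_{Q,\varphi}\,(f|_Q,B\varphi)\circ\tr_Q^P
\]
as maps to $\Sp[Y\times BS]$. Apply Theorem~\ref{thm:segal}(2) to $Y\times BS^\wedge_p$. Whenever $c_{Q,\varphi}\ne0$, the two corresponding basis elements must agree. Since $f|_Q$ is invariant under $N_P(Q)$, this means that $f\circ B\varphi\simeq f|_Q$.

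The map $f^*$ is injective, and its image consists of stable elements. If $a$ is stable, then
\[
(f^*t^*a)|_P=\Bigl(\sum c_{Q,\varphi}[P:Q]\Bigr)\,a|_P.
\]
Taking $a=1$ shows that the scalar is $1$. Finite subgroups detect $H^*(BS)$, so $a=f^*t^*a$.
\end{proof}

We need the following facts about a saturated fusion system $\cF$ over $S$. Let $\cO$ be its centric orbit category. The objects are the $\cF$-centric subgroups, and the morphisms $P\to Q$ are the $Q$-conjugacy classes of morphisms of $\cF$.

\begin{enumerate}
\item[(a)] The functors $P\mapsto Z(P)^\circ$ and $P\mapsto\pi_2(BZ(P)^\wedge_p)$ on $\cO^{\rm op}$ have no higher limits \cite[Proposition~5.8]{BLO2}.
\item[(b)] Suppose that a diagram of spaces on $\cO$ lifts the functor $P\mapsto BP$ to the homotopy category. Then its colimit is equivalent, under $BS$, to $|\cL|$ for a $p$-local compact group $(S,\cF,\cL)$ \cite[Proposition~4.6]{BLO2}.
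\item[(c)] For any $p$-local compact group, $BS\to|\cL|^\wedge_p$ is a monomorphism \cite[Theorem~6.3]{BLO2}. It induces an isomorphism $H^*(|\cL|)\cong H^*(\cF)$; see \cite[Theorem~B]{BLO1} for finite $S$, and \cite{Go} in general.
\item[(d)] The Sylow inclusion of a $p$-local finite group has a transfer \cite{Ra1}.
\item[(e)] The Sylow inclusion of a $p$-local compact group is, up to mod $p$ equivalence, the colimit of a sequence of Sylow inclusions $BS_j\to Y_j$ of $p$-local finite groups, with $S=\bigcup S_j$ \cite{Go}.
\end{enumerate}

\begin{theorem}\label{thm:main}
Let $S$ be a discrete $p$-toral group and $Y$ a connected $p$-complete space. A map $f\colon BS\to Y$ is a Sylow inclusion if and only if it is a monomorphism and has a transfer.
\end{theorem}

\begin{proof}
Let $f$ be a monomorphism with a transfer. Then $\cF$ is saturated by Theorem~\ref{thm:saturated}. Let $\cD$ be the full subcategory of spaces over $Y$ on the maps $f|_P\colon BP\to Y$, with $P$ an $\cF$-centric subgroup. The space of morphisms from $P$ to $Q$ is the fibre over $f|_P$ of $\Map(BP,BQ)\to\Map(BP,Y)$. By Lemma~\ref{lem:centric}, it consists of one copy of the fibre of $BZ(P)\to BZ(P)^\wedge_p$ for each morphism $P\to Q$ of $\cO$. This fibre is a $K(V(P),1)$, where $V(P)$ is an abelian group lying in a natural exact sequence
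\[
0\to\pi_2(BZ(P)^\wedge_p)\to V(P)\to Z(P)^\circ\to0.
\]
So the homotopy category of $\cD$ is $\cO$.

We claim that $\cD\to\cO$ has a section. If $S$ is finite, this functor is an equivalence. In general, choose a lift of each morphism and a $2$-cell for each composition. The failure of associativity is a $3$-cocycle in the standard complex for $\lim^*_{\cO}V$. By (a) it is a coboundary, so it vanishes after a change of the $2$-cells. There are no further conditions, as the mapping spaces of $\cD$ are aspherical.

The section is a diagram as in (b), together with a map from its colimit to $Y$. We obtain a $p$-local compact group $(S,\cF,\cL)$ and a map $|\cL|\to Y$ extending $f$. By (c) and Lemma~\ref{lem:stable}, this map is an isomorphism on cohomology. Hence $|\cL|^\wedge_p\simeq Y$.

Conversely, let $f$ be a Sylow inclusion. By (c), it is a monomorphism and $H^*(Y)$ is of finite type. Take $u_j\colon Y_j\to Y$ as in (e). Let $E$ be one of $\Sp[BS]$, $\Sp[Y]$, and $\Sp[Y\times BS]$. Its homotopy groups are finitely generated $\Zp$-modules. So $E^0(Y_j)$ is a profinite group, namely the limit of the values of $E^0$ on finite subcomplexes, and $E^0(Y)=\lim E^0(Y_j)$. Let $\mathcal T_j$ be the set of homotopy classes $s\colon\Sp[Y_j]\to\Sp[BS]$ such that
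\[
f\circ s\simeq u_j\qquad\text{and}\qquad(f,1)\circ s\simeq(u_j\wedge s)\circ\Delta.
\]
This set is closed. It is nonempty, since it contains the transfer of $BS_j\to Y_j$ given by (d), followed by $BS_j\to BS$. Restriction maps $\mathcal T_{j+1}$ to $\mathcal T_j$. By compactness $\lim\mathcal T_j$ is nonempty, and its elements are transfers for $f$.
\end{proof}

The bound on the torsion in \cite{ACFJS} uses only a stable splitting. The next example shows that Frobenius reciprocity cannot be omitted from Theorem~\ref{thm:main}.

\begin{example}
Let $S=(\Z/p)^2$, and let $Y$ be the $p$-completion of the pointed homotopy coequalizer of the two axes $i_1,i_2\colon B\Z/p\to BS$. Stably, $i_1-i_2$ is split by the first projection, so $f\colon BS\to Y$ has a stable section. The ring $H^*(Y)$ is the equalizer of $i_1^*$ and $i_2^*$. It contains the Dickson invariants, so $f$ is a monomorphism. It also contains all multiples of the product of the two polynomial generators, so $\Aut_\cF(S)$ is trivial. But the two axes are isomorphic in $\cF$. Hence $\cF$ is not saturated, and $f$ is not a Sylow inclusion.
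\end{example}

In the remaining sections, transfers are constructed fibrewise.

\begin{remark}\label{rem:fibrewise}
Let $F_y$ be the fibre of $f\colon BS\to Y$ over $y$. Suppose given a map of local systems $\Sp[*]\to\Sp[F_y]$ on $Y$, whose composite with the augmentation has degree prime to $p$. Then $f$ has a transfer. Indeed, the composite is an equivalence, so we may assume that it is the identity. Let $t$ be the induced map of colimits over $Y$. The colimit of any local system on $Y$ has a natural coaction of $\Sp[Y]$. For our two local systems the coactions are $\Delta$ and $(f,1)$, which gives \eqref{frob}.
\end{remark}

\section{Transfers on $p$-adic cochains}
\label{sec:cochains}

In this section $S$ is finite and $f\colon BS\to Y$ is a monomorphism, with fibre $F$. The space $Y$ is connected and $p$-complete, with cohomology of finite type and finite fundamental group. This group is then a $p$-group. Put $G=\Omega Y$, so that $F\simeq G_{hS}$. We pass between left and right actions of $G$ by inversion.

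For a spectrum $E$, write $E[K]$ for the $p$-completion of $E\wedge K_+$. We identify an abelian group with its Eilenberg--Mac\,Lane spectrum. Following Klein \cite{Kl}, set
\[
D(E)=E[G]^{hG},
\]
with the action of $G$ from the other side. We say that $Y$ \emph{satisfies duality} if $D(\F_p)\simeq\F_p$. By the Eilenberg--Moore theorem, this is the Gorenstein condition $\Hom_{C^*(Y)}(\F_p,C^*(Y))\simeq\F_p$ of \cite{DGI}, with shift zero. The \emph{order} of $Y$ is the index of the image of
\[
\pi_0D(\Zp)\to\pi_0\Zp[G]\to\Zp,
\]
where the second map is the augmentation. For a finite $p$-group $P$, the space $BP$ has order $|P|$.

\begin{lemma}\label{lem:norm}
Let $E$ be a connective spectrum whose homotopy groups are finitely generated $\Zp$-modules. The norm map $E[F]\simeq E[G]_{hS}\to E[G]^{hS}$ is an equivalence.
\end{lemma}

\begin{proof}
The first paragraph of the proof of Lemma~\ref{lem:finite} does not use the transfer. It gives classes $x_1,\dots,x_c\in H^{>0}(Y)$ over which $H^*(BS)$ is finite. View them as maps $\F_p\to\Sigma^{|x_i|}\F_p$ of $\F_p[G]$-modules, and let $L$ be the tensor product over $\F_p$ of their cones. Both $H_*(L)$ and $H^*(S;L)$ are finite. So the restriction of $L$ to the $p$-group $S$ is a perfect complex, and the Tate construction $(L\otimes\F_p[G])^{tS}$ vanishes.

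Each map $x_i\otimes\F_p[G]$ is null, since it is given by a homotopy class of $\F_p[G]$ in negative degree. Thus $L\otimes\F_p[G]$ is a sum of shifts of $\F_p[G]$. This proves the lemma for $E=\F_p$. It follows for finitely generated $\Zp$-modules by reduction mod $p$. The general case follows since both sides commute with the limit of the Postnikov tower of $E$.
\end{proof}

Restriction from $G$ to $S$ thus gives a $G$-map $r\colon D(E)\to E[F]$. Let $\epsilon\colon E[F]\to E$ be the augmentation. The norm followed by $E[G]^{hS}\to E[G]$ is the transfer of the covering $G\to F$. So the map which defines the order of $Y$ is $|S|\cdot\epsilon r$.

\begin{theorem}\label{thm:cochains}
Let $Y$ be a connected $p$-complete space with finite fundamental group and mod $p$ cohomology of finite type. Let $S$ be a finite $p$-group and $f\colon BS\to Y$ a monomorphism. The following are equivalent:
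\begin{enumerate}
\item $f$ is a Sylow inclusion;
\item $C^*(Y;\Zp)\to C^*(BS;\Zp)$ has a retraction in the derived category of $C^*(Y;\Zp)$-modules;
\item $Y$ satisfies duality and has order $|S|$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $R=C^*(Y;\Zp)$ and $B=C^*(BS;\Zp)$.

Assume (1). By Lemma~\ref{lem:stable}, $t\circ f$ is a linear combination of maps $B\varphi\circ\tr_Q^S$ with $\varphi$ in $\cF$. A homotopy $f\circ B\varphi\simeq f|_Q$ makes such a map induce an $R$-linear endomorphism of $B$. So there is an $R$-linear map $\omega\colon B\to B$ which induces the idempotent $f^*t^*$ on cohomology. The composite of $R\to B$ with the map to the telescope of $\omega$ is an equivalence. This proves (2).

Assume (2). Evaluation at $y\in Y$ makes $\Zp$ an $R$-module, so $\Hom_R(-,\Zp)$ takes $R$-modules to local systems on $Y$. By the Eilenberg--Moore theorem \cite{Dw}, applied after reduction mod $p$, it takes $R\to B$ to $\epsilon\colon\Zp[F]\to\Zp$. Hence $\epsilon$ has a $G$-equivariant section $s$. In particular, the transitive permutation module $H_0(F)$ of the $p$-group $\pi_1Y$ has an invariant element of augmentation $1$. So $F$ is connected.

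Let $(-)^\vee$ denote the dual with values in $\Zp[G]$, or in $\F_p[G]$ after reduction mod $p$. We have $(\Zp)^\vee=D(\Zp)$. By Lemma~\ref{lem:norm} we have $\Zp[F]^\vee\simeq\Zp[F]$, and $\epsilon^\vee=r$. Thus $s^\vee$ exhibits $D(\Zp)$ as a retract of $\Zp[F]$. The composite of $s$ with the transfer $\Zp[F]\to\Zp[G]$ is an element of $\pi_0D(\Zp)$ of augmentation $|S|$. So $\pi_0D(\Zp)$ is a nonzero retract of $\Zp$, and $r$ is an isomorphism on $\pi_0$. It follows that $Y$ has order $|S|$, and that $\epsilon rs^\vee s$ is an equivalence.

Reducing mod $p$, we see that $\F_p$ is a retract of $\F_p^\vee$ as an $\F_p[G]$-module. Hence $\F_p^\vee$ is a retract of $\F_p^{\vee\vee}$. Now the trivial module is reflexive over $\F_pS$, and Lemma~\ref{lem:norm} says that its induction to $G$ commutes with duality. So $\F_p[F]$ is reflexive, and so is its retract $\F_p$. Thus $D(\F_p)=\F_p^\vee$ is a nonzero retract of $\F_p$. This proves (3).

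Assume (3). The exact functor $D$ takes finitely generated $\Zp$-modules to connective spectra, and it commutes with limits of Postnikov towers. It therefore preserves the connectivity of bounded below spectra of finite type. The assembly map $E\wedge D(\Sp)\to D(E)$ is an equivalence for finite $E$. By approximation with skeleta, it is also an equivalence for $E=\F_p$. So $D(\Sp)$ is connective and $p$-complete, with the homology of the sphere. As $Y$ has order $|S|$, the map $\epsilon r\colon D(\Sp)\to\Sp[*]$ is nonzero on $H_0$, and hence is an equivalence. Then $r(\epsilon r)^{-1}$ is an equivariant section of $\epsilon\colon\Sp[F]\to\Sp[*]$. Remark~\ref{rem:fibrewise} and Theorem~\ref{thm:main} give (1).
\end{proof}

The map $B\Z/p\to(BS^1)^\wedge_p$ shows that $\Zp$ cannot be replaced by $\F_p$ in (2). The condition on the order in (3) is needed as well.

\begin{example}
Let $p$ be odd, and let $Y$ be the fibre of the unstable Adams operation $\psi^p$ on $(BS^3)^\wedge_p$. Spaces of this kind were studied in \cite{BL}. The ring $H^*(Y;\Zp)=\Zp[x_4]/(p^2x_4)$ is Noetherian. Also $H^*(Y)=\F_p[x_4]\otimes E(y_3)$, so $Y$ satisfies duality. A monomorphism $BS\to Y$ embeds $S$ in the kernel of $\psi^p$ on the maximal torus, so $|S|\le p$. Hence $H^4(Y;\Zp)$ does not embed in $H^4(BS;\Zp)$, and $Y$ is not the classifying space of any $p$-local finite group.
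\end{example}

\section{The case of $p$-compact groups and their homotopy fixed points}
\label{sec:pcg}

In this section all spectra and colimits are $p$-completed. Call a space $F$ \emph{small} if the functor of sections $\Gamma(F;-)$ on local systems of spectra preserves colimits.

A connected $p$-complete space $F$ with finite fundamental group and finite homology is small. Indeed, the homotopy groups of $\Sp[\Omega F]$ are finitely generated over $\Zp$, and its $\pi_0$ is a local ring. By Nakayama's lemma, the trivial module is then built from $\dim H_*(F)$ free cells. A space with a small finite covering of degree prime to $p$ is also small, by the transfer of the covering.

The next lemma is the $p$-complete form of the Reidemeister trace; compare \cite{LM}.

\begin{lemma}\label{lem:trace}
Let $\psi$ be a self-map of a small space $F$. There is a map $\Sp[*]\to\Sp[F^{h\psi}]$, natural for equivalences of pairs $(F,\psi)$, whose degree is the Lefschetz number of $\psi$ on $H^*(F;\Zp)\otimes\Q$.
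\end{lemma}

\begin{proof}
Let $F(x,y)$ be the space of paths from $x$ to $y$, and let $D_x$ be the spectrum of sections of $y\mapsto\Sp[F(x,y)]$. Since $\colim_xF(x,y)$ is contractible and $F$ is small, we have $\colim_xD_x\simeq\Gamma(F;\Sp[*])$. The unit section, followed by evaluation at $y=\psi(x)$, gives
\[
\Sp[*]\to\colim_xD_x\to\colim_x\Sp[F(x,\psi x)]=\Sp[F^{h\psi}].
\]
The composite with the augmentation factors through the map $\colim_xD_x\to\Sp[F]\wedge\Gamma(F;\Sp[*])$ which collapses the path spaces. This map sends the unit section to the coevaluation of the dualizable spectrum $\Sp[F]$. So the degree is the trace of $\psi$ on $\Sp[F]$.
\end{proof}

\begin{theorem}\label{thm:chevalley}
Let $X$ be a connected $p$-compact group. Let $\psi$ be a self-equivalence of $BX$ such that $1$ is not an eigenvalue of $\psi^*$ on the indecomposables of $H^*(BX;\Zp)\otimes\Q$. Then $BX^{h\psi}$ is the classifying space of a $p$-local finite group.
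\end{theorem}

\begin{proof}
Let $T$ be a maximal torus, $N$ its normalizer, and $W$ the Weyl group. We use three facts from \cite[\S9]{DW}. The ring $H^*(BX;\Zp)\otimes\Q$ consists of the $W$-invariant polynomial functions on $V=\pi_2(BT)\otimes\Q$. The fibre $X/N$ of $BN\to BX$ has $\widetilde H^*(X/N;\Zp)\otimes\Q=0$. Its covering $X/N_p$, given by a Sylow $p$-subgroup of $W$, is $p$-complete with finite homology and finite fundamental group. So $X/N$ is small.

The map $\psi$ lifts to a self-equivalence of $BN$ \cite[Lemma~4.1]{AGMV}, again denoted by $\psi$. By hypothesis, the elements $\psi^*a-a$ generate the augmentation ideal of $H^*(BX;\Zp)\otimes\Q$. If $w\psi$ fixes a vector of $V$, for some $w\in W$, then all invariants of positive degree vanish on that vector, so it is zero. Thus $1-w\psi$ is injective on $\pi_2(BT)$, with finite cokernel. The fibres of $BN^{h\psi}\to BW^{h\psi}$ are the classifying spaces of these cokernels. It follows that $BN^{h\psi}$ is a finite disjoint union of classifying spaces of finite groups.

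Put $Y=BX^{h\psi}$. This space is connected and nilpotent, and its homotopy groups are finitely generated $\Zp$-modules. So it is $p$-complete. A point $y\in Y$ determines a self-equivalence $\psi_y$ of a fibre $X/N$. The fibre of $BN^{h\psi}\to Y$ over $y$ is $(X/N)^{h\psi_y}$. Lemma~\ref{lem:trace} gives a map of local systems $\Sp[*]\to\Sp[(X/N)^{h\psi_y}]$ of degree $1$. Its projection to the summand given by some component $B\Pi$ of $BN^{h\psi}$ has degree prime to $p$. Let $S$ be a Sylow $p$-subgroup of the finite group $\Pi$, and compose with the fibrewise transfer of the covering $BS\to B\Pi$. By Remark~\ref{rem:fibrewise}, the map $f\colon BS\to Y$ has a transfer.

It remains to see that $f$ is a monomorphism. The fibres of $BN^{h\psi}\to BN$ and of $BN\to BX$ are $N$ and $X/N$. A map from $B\Z/p$ to either of them factors through $T$ or $X/N_p$, and so is null by the Sullivan conjecture \cite{La}. Hence an essential map $B\Z/p\to B\Pi$ remains essential in $BX$, and therefore in $Y$. Theorem~\ref{thm:main} completes the proof.
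\end{proof}

\begin{remark}
For $\psi=1$, Lemma~\ref{lem:trace} followed by evaluation $F^{h\psi}\to F$ gives a fibrewise transfer of degree $\chi(F)$. Apply this to $F=X/N_p$, whose Euler characteristic is prime to $p$. Theorem~\ref{thm:main} then recovers the theorem of \cite{BLO2} that $BX$ is the classifying space of a $p$-local compact group.
\end{remark}

\appendix
\section{}

We collect here the statements about limits which were used in Section~\ref{sec:segal}. They are variants of known results. See \cite{Sh} for the convergence of the homology spectral sequence of a cosimplicial space.

\begin{lemma}\label{lem:limits}
Mod $p$ homology commutes with products of connective spectra. Geometric fixed points commute with products of connective genuine $P$-spectra. The corresponding functors to spectra therefore commute with limits of towers of connective objects, and with their $p$-completion.
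\end{lemma}

\begin{proof}
The first functor is the smash product with $H\F_p$. The second is the smash product with the cofibre of $E\mathcal P_+\to S^0$, followed by fixed points, where $\mathcal P$ is the family of proper subgroups. In both cases we smash with a complex having finitely many cells in each dimension. A finite skeleton is dualizable, so smashing with it commutes with products. In any given degree, a sufficiently large skeleton gives the same homotopy group as the whole complex, for all connective spectra at once.
\end{proof}

\begin{lemma}\label{lem:proacyclic}
Let $(E_m)$ be a tower of bounded below spectra with finitely generated homotopy groups. If $\colim H^*(E_m)=0$, then $\lim(E_m)^\wedge_p\simeq0$. No uniform lower bound is assumed.
\end{lemma}

\begin{proof}
Let $L$ be a spectrum whose total homotopy is a finite $p$-group. By induction on its order, $\colim_m[E_m,L]=0$. Take for $L$ a Postnikov truncation of $E_m/p^n$. We find that, for given $k$, $m$, and $n$, the map $\pi_k(E_{m'})^\wedge_p\to\pi_k(E_m/p^n)$ is zero for large $m'$. Since $\pi_k(E_m)^\wedge_p$ embeds in the limit over $n$ of these groups, we have $\lim_m\pi_k(E_m)^\wedge_p=0$. The $\lim^1$ terms vanish by compactness.
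\end{proof}

\begin{proposition}\label{prop:tot}
Let $Z^\bullet$ be a cosimplicial $p$-finite space. Suppose that the homotopy groups of $Z^n$ vanish above a degree independent of $n$. Then $\Sp[\Tot Z^\bullet]\to\Tot\Sp[Z^\bullet]$ is an equivalence.
\end{proposition}

\begin{proof}
The partial totalization $\Tot_m$ is a finite limit, and $\Tot Z^\bullet\simeq\Tot_mZ^\bullet$ for large $m$. By the Eilenberg--Moore theorem \cite{Dw,Lu}, the functor $C^*(-;\F_p)$ takes finite limits of $p$-finite spaces to finite colimits of $E_\infty$-algebras over $\F_p$. Letting $m$ grow, we see that $C^*(\Tot Z^\bullet)$ is the geometric realization of $C^*(Z^\bullet)$ in $E_\infty$-algebras. Such realizations are computed on underlying spectra. Therefore
\[
H^*(\Tot Z^\bullet)\cong\colim_mH^*(\Tot_m\Sigma^\infty_+Z^\bullet).
\]
Now apply Lemma~\ref{lem:proacyclic} to the cofibres of the maps $\Sigma^\infty_+\Tot Z^\bullet\to\Tot_m\Sigma^\infty_+Z^\bullet$.
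\end{proof}

\end{document}
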